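\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\B{{\cal B}}
\def\D{{\cal D}}
\def\F{{\cal F}}
\def\H{{\cal H}}
\def\J{{\cal J}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\R{{\cal R}}
\def\V{{\cal V}}
\def\Q{\Omega}
\def\b{\beta}
\def\d{\delta}
\def\k{\kappa}
\def\s{\sigma}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\Tr{\mathrm{Tr}}
\def\ot{\otimes}
\def\vt{\mathbin{\bar\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title{Maximal Temperature\\ and the Splitting Distance\\ of Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the distance at which the split property breaks down in three
families of conformal nets on $S^1$ with maximal temperature $\b_0^{-1}$.
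For the nets of D'Antoni, Longo and Radulescu on the full Fock space, an
inclusion of interval algebras is split if the inner distance is at least
$\b_0/2$, and has trivial relative commutant otherwise. This follows from a
dichotomy for all inclusions of free Araki--Woods factors given by standard
subspaces. The value $\b_0/2$ is an upper bound for every net, and it is
attained by local nets with any prescribed maximal temperature. The method
also shows that free products of finitely many Borchers triples have trivial
double cone algebras.
\end{abstract}

\section{Introduction}

This paper concerns the quantitative relation between the growth of the energy
levels of a M\"obius covariant net $\A$ on $S^1$ and the statistical
independence of its local algebras.

Both can be measured by a number. If $L_0$ is the conformal Hamiltonian, let
$$
\b_0=\inf\{\b>0:\ \Tr(e^{-\b L_0})<\infty\}
$$
be the inverse maximal temperature. A pair of intervals $I\Subset\tilde I$ is
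M\"obius equivalent to $(-1,1)\subset(-e^{\d},e^{\d})$ for a unique $\d>0$,
its \emph{inner distance}. The \emph{splitting distance} $\d_0$ is the
infimum of the $\d$ for which there is a type I factor between $\A(I)$ and
$\A(\tilde I)$. Thus the split property means $\d_0=0$.

D'Antoni, Longo and Radulescu \cite{DLR} proved that $\b_0=0$ implies
$\d_0=0$. Their main examples are non-local nets $\A_n$ on the full Fock
space with $\b_0$ arbitrarily small and $\d_0>0$. The obstruction they use is
that the local algebras are not hyperfinite, and this gives no value for
$\d_0$. Buchholz, D'Antoni and Longo \cite{BDL} later obtained $\d_0\le\b_0$
for every net. Both numbers vanish for diffeomorphism covariant local nets
\cite{MTW,HT}. For free fields on Minkowski space with a Hagedorn spectrum,
the upper and lower bounds on the splitting distance in \cite{DDFL,HK} differ
by a factor $2$.

A related question is whether an inclusion that is not split still has a
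non-trivial relative commutant. For second quantizations of standard subspaces
$K\subset H$, including the one on the full Fock space, Correa da Silva and
Lechner \cite{CL} show that it is large if
$\|\Delta_H^{1/4}\Delta_K^{-1/4}\|_1<1$, and trivial for half-sided modular
inclusions. Subsequent work with Giorgetti, surveyed in \cite{CdS}, obtains
triviality from the non-compactness of a one-particle modular map. Longo,
Tanimoto and Ueda \cite{LTU} obtain triviality for free products of infinitely
many copies of an inclusion, and leave the case of finitely many Borchers
triples open. None of these results applies to $\A_n$ at short distance.

Here we settle the question on the full Fock space. For any standard subspaces
$K\subset H$ of an infinite-dimensional Hilbert space, the associated
inclusion of free Araki--Woods factors is split if
$$
\|\Delta_H^{1/4}\Delta_K^{-1/4}\|_2\le 1\ ,
$$
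where $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and has trivial relative
commutant in all other cases (Theorem \ref{dich}). For the nets $\A_n$ this
gives
$$
\A_n(I)\subset\A_n(\tilde I)\ \text{ is split if }\ \d\ge\b_0/2,\qquad
\A_n(I)'\cap\A_n(\tilde I)=\CC\ \text{ if }\ \d<\b_0/2
$$
(Theorem \ref{boltz}). The critical distance belongs to the split side,
although $\Tr(e^{-\b_0L_0})$ diverges.

The inequality $\d_0\le\b_0/2$ holds for every net. This is a simple variation
on \cite{BDL}, and the Hilbert--Schmidt norm behind it has recently been used
by Xu \cite{Xu} to bound mutual information. Our point is that it cannot be
improved, even for \emph{local} nets: equality holds for all Bose second
quantization nets, and these realize every maximal temperature (Theorem
\ref{local}). The main theorem of \cite{DLR} therefore holds with locality in
place of twisted locality, at a prescribed temperature, and with the exact
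splitting distance.

Finally we treat free products. Their splitting distance is again $\b_0/2$,
and the question of \cite{LTU} has a negative answer (Corollaries
\ref{freenets} and \ref{borchers}).

\section{General properties of inclusions and nets}

Hilbert spaces are separable, scalar products are linear in the second
variable, and $\odot$ is the algebraic tensor product. The state given by a
vacuum vector $\Q$ is denoted by $\omega$.

\emph{Conformal nets} are understood as in \cite[Section 2]{DLR}: they are
isotonous, covariant under a positive energy representation $U$ of the
universal cover of $PSL(2,\RR)$, and have a vacuum $\Q$. We always assume that
the net is non-trivial, that the vacuum is unique, and that twisted locality
holds (as it does for local nets). By \cite[Theorem 2.1, Propositions 2.2 and
2.4]{DLR}, each $\A(I)$ is then a type III$_1$ factor with $\Q$ cyclic and
separating, and its modular group is $U(\Lambda_I(-2\pi t))$, where
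$\Lambda_I$ is the dilation group of $I$. The rotation by $\vartheta$ is
$e^{i\vartheta L_0}$; the Hamiltonian in \cite[Section 3]{DLR} is $2\pi L_0$.

The following criterion is well known, see \cite{DAL}.

\begin{Lemma}\label{split}
Let $\N\subset\M$ be type III factors with a common cyclic and separating
vector $\Q$. The inclusion is split if and only if $x\ot y\mapsto\omega(xy)$
extends from $\N\odot\M'$ to a normal functional on $\N\vt\M'$.
\end{Lemma}
\begin{proof}
An intermediate type I factor makes the map $x\ot y\mapsto xy$ normal.
Conversely, a normal extension is a state, and its GNS representation is
$x\ot y\mapsto xy$. This is a normal representation of a type III factor, so it
is unitarily equivalent to the one on $\H\ot\H$. The factor corresponding to
$B(\H)\ot1$ lies between $\N$ and $\M$.
\end{proof}

Let $K\subset H$ be standard subspaces of $\H$, with Tomita operators
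$S_K=J_K\Delta_K^{1/2}$ and $S_H=J_H\Delta_H^{1/2}$. The symplectic complement
$H'$ has Tomita operator $S_H^*$ and modular operator $\Delta_H^{-1}$. Put
$$
E=K+iK,\qquad F=H'+iH',
$$
and write $h^\sharp=S_Kh$ for $h\in E$ and $k^\sharp=S_{H'}k$ for $k\in F$.
There is a unique contraction $T$ with $T\Delta_K^{1/4}h=\Delta_H^{1/4}h$ for
$h\in E$, see \cite{BDL}. We set
$$
\tau=\Tr(T^*T)\in(0,\infty].
$$
On $\H\ot\H$ consider $S=S_K\ot S_{H'}=JD^{1/2}$, where
$D=\Delta_K\ot\Delta_H^{-1}$. On $\D=E\odot F$ define a linear functional by
\begin{equation}\label{b}
b(h\ot k)=\ip{h^\sharp}{k}=\ip{TJ_K\Delta_K^{1/4}h}{\Delta_H^{-1/4}k}.
\end{equation}
It satisfies $b(SX)=\overline{b(X)}$. Since $\Delta_K^{1/4}E$ and
$\Delta_H^{-1/4}F$ are dense, the second expression in (\ref{b}) gives
\begin{equation}\label{sup}
\tau=\sup_{0\ne X\in\D}\frac{|b(X)|^2}{\|D^{1/4}X\|^2}\ .
\end{equation}
If $\tau<\infty$ there is thus a vector $\Theta\in\H\ot\H$ such that
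\begin{equation}\label{theta}
b(X)=\ip{\Theta}{D^{1/4}X},\qquad \|\Theta\|^2=\tau,\qquad J\Theta=\Theta,
\end{equation}
the last equality being a consequence of $b(SX)=\overline{b(X)}$.

These notations apply in particular to von Neumann algebras $\N\subset\M$ with
a common cyclic and separating vector $\Q$, with $K$ and $H$ the closures of
$\N_{\rm sa}\Q$ and $\M_{\rm sa}\Q$. Then $b(x\Q\ot y\Q)=\omega(xy)$ for
$x\in\N$, $y\in\M'$, and (\ref{sup}) remains true with $\N\Q\odot\M'\Q$ in
place of $\D$.

For intervals, $T$ is computed in \cite[Proposition 3.1]{BDL}. Let $U$ be any
positive energy representation, and let $\Delta_I^{it}=U(\Lambda_I(-2\pi t))$.
If $\tilde I$ is the upper semicircle and $I\Subset\tilde I$ is symmetric about
the vertical axis, with inner distance $\d$, then
\begin{equation}\label{bdl}
T=e^{-\d L_0}U(g),
\end{equation}
where $g$ is the dilation of the right semicircle with $gI=\tilde I$. By
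covariance, $\tau=\Tr(e^{-2\d L_0})$ for every pair of intervals at inner
distance $\d$.

\begin{Prop}\label{upper}
Let $\A$ be a conformal net with $\Tr(e^{-\b L_0})<\infty$. Then
$\A(I)\subset\A(\tilde I)$ is split whenever $\d\ge\b/2$. In particular
$\d_0\le\b_0/2$.
\end{Prop}
\begin{proof}
Put $\N=\A(I)$ and $\M=\A(\tilde I)$. As $\tau<\infty$, the functional
$z\mapsto\ip{\Theta}{D^{1/4}z(\Q\ot\Q)}$ on $\N\vt\M'$ extends
$x\ot y\mapsto\omega(xy)$. Now $D$ is the modular operator of $\N\vt\M'$ for
$\Q\ot\Q$, so $\|D^{1/4}z(\Q\ot\Q)\|\le\|z\|$. Approximating $\Theta$ by
vectors in the domain of $D^{1/4}$, we see that the functional is a norm limit
of normal ones. Lemma \ref{split} applies.
\end{proof}

\subsection{Two lemmas on relative commutants}

Let $\N\subset\M$ have a common cyclic and separating vector $\Q$, and let
$\V$ be the orthogonal complement of $(\N'\cap\M)\Q$. Then $\N'\cap\M=\CC$ if
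and only if $\V=\Q^\perp$. The first lemma produces vectors in $\V$.

\begin{Lemma}\label{perp}
If $Q_n\in\N\vee\M'$, $Q_n\Q\to\xi$ and $Q_n^*\Q\to0$, then $\xi\in\V$.
\end{Lemma}
\begin{proof}
For $x\in\N'\cap\M$ we have
$\ip{x\Q}{Q_n\Q}=\ip{Q_n^*\Q}{x^*\Q}\to0$.
\end{proof}

The second lemma is where the value $\tau=1$ enters. It shows that, after
taking tensor powers, the norm $\|D^{1/4}X\|$ in (\ref{sup}) can be traded for
the two norms $\|X\|$ and $\|SX\|$. We keep the symbols $b$ and $S$ for their
tensor powers.

\begin{Lemma}\label{power}
Let $S=JD^{1/2}$ be the Tomita operator of a standard subspace, and let $\D$ be
a linear subspace of its domain, invariant under $S$ and $D^{it}$, $t\in\RR$.
Let $b$ be a linear functional on $\D$ such that $b(SX)=\overline{b(X)}$ and
$t\mapsto b(D^{it}X)$ is bounded and continuous for each $X\in\D$. Suppose that
$|b(X_0)|>\|D^{1/4}X_0\|$ for some $X_0\in\D$. Then there are $p\ge1$ and
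$X\in\D^{\odot p}$ with
$$
b(X)=1,\qquad SX=X,\qquad \|X\|<1 .
$$
\end{Lemma}
\begin{proof}
Normalize $b(X_0)=1$. Since $\|D^{1/4}SX_0\|=\|D^{1/4}X_0\|$, we may replace
$X_0$ by $\frac12(X_0+SX_0)$ and assume that $SX_0=X_0$ and
$q=\|D^{1/4}X_0\|<1$. The vectors $X_t=D^{it}X_0$ are fixed by $S$, so $b(X_t)$
is real. With $\s=\log D^{\ot p}$ we have
$$
\Bigl\|\int e^{-t^2}X_t^{\ot p}\,dt\Bigr\|
=\sqrt\pi\,\bigl\|e^{-\s^2/4-\s/4}(D^{1/4}X_0)^{\ot p}\bigr\|\le 2q^p .
$$
Choose $q<q_1<1$ and $\varepsilon>0$ with $b(X_t)\ge q_1$ for
$|t|\le\varepsilon$. For even $p$,
$$
\int e^{-t^2}b(X_t)^p\,dt\ge2\varepsilon e^{-\varepsilon^2}q_1^p ,
$$
and this exceeds $2q^p$ if $p$ is large. Approximating both integrals by the
same finite Riemann sum, we get $X=\sum_jc_jX_{t_j}^{\ot p}$ with $c_j>0$ and
$b(X)>\|X\|$. Divide by $b(X)$.
\end{proof}

\section{Maximal temperature and the splitting distance}

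\subsection{Boltzmann statistics}

Let $\H$ be infinite-dimensional and let $\F(\H)=\bigoplus_{n\ge0}\H^{\ot n}$
be the full Fock space. Denote by $\ell(h)$ and $r(h)$ the left and right
creation operators, and by $Z$ the unitary that reverses the order of the
tensor factors, so that $Z\ell(h)Z=r(h)$. For a standard subspace $H$ put
$$
\A(H)=\{\ell(h)+\ell(h)^*:\ h\in H\}''.
$$
We use the following results of Shlyakhtenko \cite{S}, see also \cite{Va}. The
vacuum is cyclic and separating for $\A(H)$, the commutant is
$\A(H)'=Z\A(H')Z$, and $\A(H)$ is a factor, of type III unless $\Delta_H=1$.

Fix standard subspaces $K\subset H$ and put $\N=\A(K)$, $\M=\A(H)$. The symbols
$\tau$, $b$, $\D$, $D$, $S$, $J$ refer to the one-particle inclusion
$K\subset H$. Observe that
\begin{equation}\label{unb}
b\ \text{ is unbounded for the norm of }\ \H\ot\H .
\end{equation}
Otherwise $S_K$ would be a Hilbert--Schmidt operator with square $1$ on an
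infinite-dimensional space. Hence both $\ker b$ and $\{X\in\D:\ b(X)=1\}$ are
dense in $\H\ot\H$.

For $h_i\in E$ and $k_i\in F$, the Wick products (see e.g.\ \cite{HR}) are
\begin{align*}
W(h_1\ot\cdots\ot h_m)&=\sum_{j=0}^m\ell(h_1)\cdots\ell(h_j)\,
\ell(h_{j+1}^\sharp)^*\cdots\ell(h_m^\sharp)^*,\\
W'(k_1\ot\cdots\ot k_n)&=\sum_{j=0}^nr(k_1)\cdots r(k_j)\,
r(k_{j+1}^\sharp)^*\cdots r(k_n^\sharp)^* .
\end{align*}
Together with $1$, they span weakly dense $*$-subalgebras of $\N$ and $\M'$
respectively. The adjoint is obtained by reversing the letters and applying
$\sharp$ to each of them. Directly from the definition,
\begin{multline}\label{wick}
W(h_1\ot\cdots\ot h_m)W'(k_1\ot\cdots\ot k_n)\Q\\
=\sum_{j=0}^{\min(m,n)}\Bigl(\prod_{i=0}^{j-1}b(h_{m-i}\ot k_{n-i})\Bigr)\,
h_1\ot\cdots\ot h_{m-j}\ot k_{n-j}\ot\cdots\ot k_1 .
\end{multline}
We say that $j$ pairs are \emph{contracted} in the $j$-th term.

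\begin{Prop}\label{irr}
If $\tau>1$, then $\N'\cap\M=\CC$.
\end{Prop}
\begin{proof}
By (\ref{sup}) and Lemma \ref{power} there is $X\in\D^{\odot p}$ with $b(X)=1$,
$SX=X$ and $\|X\|<1$. Collecting the factors in $E$ and those in $F$, write
$X^{\ot n}$ as a finite sum $\sum_\alpha v_\alpha\ot v'_\alpha$ with
$v_\alpha\in E^{\odot np}$ and $v'_\alpha\in F^{\odot np}$, and put
$$
\psi_n=\sum_\alpha W(v_\alpha)W'(v'_\alpha)\Q .
$$
Expand $\psi_n$ by (\ref{wick}). The fully contracted term is $\Q$. The term in
which $ip+j$ pairs are left uncontracted, $0\le i<n$, $1\le j\le p$, is up to a
permutation of tensor factors
$$
X^{\ot i}\ot(\mathrm{id}^{\ot j}\ot b^{\ot(p-j)})X .
$$
It does not depend on $n$, and its norm is $O(\|X\|^i)$. So $\psi_n$ converges
to a vector $\psi\in\F(\H)$.

Now take $\sum_ih_i\ot k_i\in\ker b$, $g\in E$ and $a\in E^{\odot m}$, $m\ge0$.
Set
$$
Q_n=\sum_{i,\alpha}W(h_i\ot a\ot g\ot v_\alpha)\,W'(k_i\ot v'_\alpha)
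\in\N\vee\M'.
$$
By (\ref{wick}), separating the terms with at most $np$ contractions from the
one with $np+1$,
$$
Q_n\Q=\sum_i\bigl(h_i\ot a\ot g\ot\psi_n\ot k_i
+\ip{g^\sharp}{k_i}\,h_i\ot a\bigr).
$$
In $Q_n^*\Q$, on the other hand, the first pair to be contracted is
$h_i^\sharp\ot k_i^\sharp$. Every term with at least one contraction therefore
contains the factor $\sum_ib(h_i^\sharp\ot k_i^\sharp)=0$. The uncontracted
term has norm $C\|SX\|^n$, with $C$ independent of $n$, so $Q_n^*\Q\to0$.

By Lemma \ref{perp}, $\lim Q_n\Q\in\V$. This limit is a bounded linear function
of $\sum_ih_i\ot k_i\in\H\ot\H$, and $\ker b$ is dense. Hence
$$
\xi\ot a\ot g\ot\psi\ot\eta+\ip{g^\sharp}{\eta}\,\xi\ot a\in\V,
\qquad \xi,\eta\in\H,\ g\in E.
$$
Sum these vectors over the terms of a tensor $X'=\sum_jg_j\ot\eta_j\in\D$ with
$b(X')=1$. The result differs from $\xi\ot a$ by a vector of norm
$\|\xi\|\,\|a\|\,\|\psi\|\,\|X'\|$, and $\|X'\|$ can be taken arbitrarily small
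by (\ref{unb}). Thus $\xi\ot a\in\V$. These vectors are total in $\Q^\perp$.
\end{proof}

For $\tau<1$ the split property could be obtained as in Proposition
\ref{upper}. That argument breaks down at $\tau=1$, where the second
quantization of $T$ is no longer Hilbert--Schmidt. We use instead the classical
decomposition of a random walk at its minimum, which underlies the
Wiener--Hopf factorization \cite[Chapter XII]{Fe}.

\begin{Prop}\label{crit}
If $\tau\le1$, then $\N\subset\M$ is split.
\end{Prop}
\begin{proof}
If $\Delta_K=1$ or $\Delta_H=1$, then $S_K\subset S_H$ forces $K=H$, so $T=1$
and $\tau=\infty$. Hence $\N$ and $\M$ are type III factors, and by Lemma
\ref{split} it is enough to find a normal functional $\varphi$ on $\N\vt\M'$
with $\varphi(x\ot y)=\omega(xy)$.

Let $\Theta$ be as in (\ref{theta}), and let $\mu$ be the distribution of
$\log D$ in the unit vector $\tau^{-1/2}\Theta$. It is symmetric because
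$J\Theta=\Theta$. It is not concentrated at $0$, since $D^{1/4}\Theta=\Theta$
would contradict (\ref{unb}).

On $(\H\ot\H)^{\ot n}$ consider the commuting selfadjoint operators
$\s_j=\log(D^{\ot j}\ot1)$, $0\le j\le n$, with $\s_0=0$. Their joint spectral
measure in $\Theta^{\ot n}$ is $\tau^n$ times the law of the random walk with
step distribution $\mu$, which we also denote by $(\s_j)$. Let $p_n$ and $q_n$
be the spectral projections of the events
$$
\{\s_n<\s_i\ \text{ for } 0\le i<n\}\qquad\text{and}\qquad
\{\s_i\ge0\ \text{ for } 0\le i\le n\},
$$
with $p_0=q_0=1$. The projection $p_j\ot q_{n-j}$ corresponds to the event that
$j$ is the first index at which $\s_0,\dots,\s_n$ is minimal. Hence
\begin{equation}\label{wh}
\sum_{j=0}^np_j\ot q_{n-j}=1 .
\end{equation}
Put
$$
A_n=e^{\s_n/4}p_n\Theta^{\ot n},\qquad C_n=e^{-\s_n/4}q_n\Theta^{\ot n}.
$$
Using $\tau\le1$, together with the symmetry of $\mu$ for $A_n$ and the
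reversal of the steps for $C_n$, we get
$$
\|A_n\|^2,\ \|C_n\|^2\ \le\ c_n:=
\mathbb E\bigl[e^{-\s_n/2};\ \s_n\ge\s_i\ \text{ for all } i\le n\bigr].
$$
Let $\nu=\min\{n\ge1:\ \s_n\ge0\}$ and
$\theta=\mathbb E[e^{-\s_\nu/2};\ \nu<\infty]$. Then $\theta<1$, because
$\s_1>0$ with positive probability. The walk starts afresh at each time at
which it equals its running maximum, so
$$
\sum_{n\ge0}c_n=\sum_{k\ge0}\theta^k<\infty .
$$
Identify $(\H\ot\H)^{\ot n}$ with
$\H^{\ot n}\ot\H^{\ot n}\subset\F(\H)\ot\F(\H)$. Let $\J_n$ be the antiunitary
$J^{\ot n}$ followed by the reversal of the $n$ factors $\H\ot\H$. We have shown
that
$$
A=\sum_nA_n,\qquad C=\sum_n\J_nC_n
$$
are vectors in $\F(\H)\ot\F(\H)$.

With $(e_i)$ an orthonormal basis of $\H$, define maps on $B(\F(\H))$ by
$$
\Phi(x)=x-\sum_ir(e_i)\,x\,r(e_i)^*,\qquad \Phi'(y)=\Phi(ZyZ).
$$
They are differences of normal completely positive maps, so $\Phi\ot\Phi'$ is
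well defined and normal. Left and right creation operators commute, and
$1-\sum_ir(e_i)r(e_i)^*$ is the projection onto $\CC\Q$. Therefore
$$
\Phi\bigl(W(h_1\ot\cdots\ot h_m)\bigr)=\sum_{j=0}^m
|h_1\ot\cdots\ot h_j\rangle\langle h_m^\sharp\ot\cdots\ot h_{j+1}^\sharp| ,
$$
and the same formula holds for $\Phi'(W'(k_1\ot\cdots\ot k_n))$ with $k$ in
place of $h$. Define the normal functional
$$
\varphi(z)=\ip{A}{(\Phi\ot\Phi')(z)\,C},\qquad z\in\N\vt\M'.
$$
Let $x=W(h_1\ot\cdots\ot h_m)$ and $y=W'(k_1\ot\cdots\ot k_n)$. Since $A$ and
$C$ have the same degree in the two copies of $\F(\H)$, we have
$\varphi(x\ot y)=0$ if $m\ne n$. If $m=n$, put $X_i=h_i\ot k_i$,
$w_j=X_1\ot\cdots\ot X_j$ and $w'_j=X_{j+1}\ot\cdots\ot X_n$. Then
$SX_n\ot\cdots\ot SX_{j+1}=\J_{n-j}e^{\s_{n-j}/2}w'_j$, and so
\begin{align*}
\varphi(x\ot y)
&=\sum_{j=0}^n\ip{A_j}{w_j}\,\ip{C_{n-j}}{e^{\s_{n-j}/2}w_j'}\\
&=\sum_{j=0}^n\ip{(p_j\ot q_{n-j})\Theta^{\ot n}}{e^{\s_n/4}w_n}
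=\prod_{i=1}^nb(X_i)
\end{align*}
by (\ref{wh}) and (\ref{theta}). In both cases $\varphi(x\ot y)=\omega(xy)$ by
(\ref{wick}). Both sides are separately normal, so the equality holds for all
$x\in\N$ and $y\in\M'$.
\end{proof}

The two propositions give the following dichotomy.

\begin{Thm}\label{dich}
Let $K\subset H$ be standard subspaces of an infinite-dimensional Hilbert
space. The following are equivalent:
\begin{itemize}
\item[$(i)$] $\A(K)\subset\A(H)$ is split.
\item[$(ii)$] $\A(K)'\cap\A(H)\ne\CC$.
\item[$(iii)$] $\|\Delta_H^{1/4}\Delta_K^{-1/4}\|_2\le1$.
\end{itemize}
\end{Thm}
\begin{proof}
$(ii)\Rightarrow(iii)$ is Proposition \ref{irr} and $(iii)\Rightarrow(i)$ is
Proposition \ref{crit}. Assume $(i)$ and let $\B$ be an intermediate type I
factor. If the relative commutant were trivial, then $\B'\cap\A(H)=\CC$, so
$\A(H)=\B$. But $\A(H)$ is of type III or, if $\Delta_H=1$, of type II$_1$.
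\end{proof}

We turn to nets. Let $u_n$, $n\ge1$, be the irreducible representation of
$PSL(2,\RR)$ with lowest weight $n$. Let $H^{(n)}(I)$ be its net of standard
subspaces, given by the $(n-1)$-th derivative of the $U(1)$-current
\cite{GLW}. For a non-zero representation $u=\bigoplus_nm_nu_n$, with
$m_n\in\{0,1,\dots,\infty\}$, let $H_u(I)$ be the corresponding direct sum. The
character of $u$ is
$$
\chi(\b)=\frac{1}{1-e^{-\b}}\sum_{n\ge1}m_ne^{-\b n}.
$$
Then $\A_u(I)=\A(H_u(I))$ is a twisted local conformal net, and for $u=u_n$ it
is the net $\A_n$ of \cite{DLR}.

\begin{Thm}\label{boltz}
Let $\b_0^{-1}$ be the maximal temperature of $\A_u$, and let
$I\Subset\tilde I$ have inner distance $\d$.
\begin{itemize}
\item[$(i)$] If $\d\ge\b_0/2$, then $\A_u(I)\subset\A_u(\tilde I)$ is split.
\item[$(ii)$] If $\d<\b_0/2$, then $\A_u(I)'\cap\A_u(\tilde I)=\CC$.
\end{itemize}
Every $\b_0\in(0,\infty)$ occurs for some $u$.
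\end{Thm}
\begin{proof}
On the full Fock space $\Tr(e^{-\b L_0})=\sum_{k\ge0}\chi(\b)^k$, so
$\b_0=\inf\{\b:\chi(\b)<1\}$. The function $\chi$ is right continuous, and
strictly decreasing where it is finite. Hence $\chi(\b)\le1$ if and only if
$\b\ge\b_0$. By (\ref{bdl}) the inclusion $H_u(I)\subset H_u(\tilde I)$ has
$\tau=\chi(2\d)$, and Theorem \ref{dich} gives $(i)$ and $(ii)$.

Given $\b_0$, put $q=e^{-\b_0}$ and choose inductively $m_n$ as the largest
integer with $\sum_{j\le n}m_jq^j\le1-q$. The remainder at step $n$ is less
than $q^n$, so $\chi(\b_0)=1$.
\end{proof}

\emph{Remark.} For $\A_n$, the number $q=e^{-\b_0}$ solves $q^n+q=1$. For
instance, the inclusion $\A_1((-1,1))\subset\A_1((-R,R))$ is split for
$R\ge\sqrt2$ and has trivial relative commutant for $1<R<\sqrt2$. The criteria
of \cite{BDL,CL} cover $R>2$. The closing remark of the preprint version of
\cite{DLR}, that $\A_n$ is not distal split, has to be discarded, as is already
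clear from \cite{BDL}.

\subsection{Local nets with a maximal temperature}

With $u$ as above, let $\R_u(I)$ be the von Neumann algebra on the symmetric
Fock space generated by the Weyl operators $e^{i\phi(h)}$, $h\in H_u(I)$. The
field is normalized by $\omega(\phi(h)\phi(k))=\ip hk$. Then $\R_u$ is a local
conformal net. Its partition function is $\prod_\lambda(1-e^{-\b\lambda})^{-1}$,
where $\lambda$ runs over the one-particle energy levels, so
\begin{equation}\label{bose}
\Tr(e^{-\b L_0})<\infty\ \Leftrightarrow\ \sum_nm_ne^{-\b n}<\infty .
\end{equation}
As in \cite{DDFL,HK}, we disprove the split property by adding up the
correlations of infinitely many independent fields. We need a lower bound with
the correct exponential rate.

\begin{Lemma}\label{corr}
If $I\Subset\tilde I$ has inner distance $\d$, there are unit vectors
$h\in H^{(n)}(I)$ and $k\in H^{(n)}(\tilde I)'$ with
$$
\ip hk\ge\tfrac12\,e^{-\d n-\pi\sqrt{2n}} .
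$$
\end{Lemma}
\begin{proof}
Place the intervals as in (\ref{bdl}), and let $\Delta$ and $J$ be the modular
operator and conjugation of $H^{(n)}(\tilde I)$. Since $J$ commutes with $L_0$,
there is a lowest weight unit vector $e$ with $Je=e$. In terms of the usual
generators, $\log\Delta=\pm i\pi(L_1-L_{-1})$, with $L_1e=0$ and
$\|L_{-1}e\|^2=2n$. Thus $\|(\log\Delta)e\|=\pi\sqrt{2n}$.

Let $P$ be the spectral projection of $\log\Delta$ for $[-a,a]$, where
$a=2\pi\sqrt{2n}$. Then $\|Pe\|^2\ge3/4$ by Chebyshev's inequality, and
$JPe=Pe$. The vector $f=\Delta^{-1/4}Pe$ therefore belongs to
$H^{(n)}(\tilde I)$, and $\|f\|\le e^{a/4}$. Put
$$
h=u_n(g)^*f\in H^{(n)}(I),\qquad k=Jf\in H^{(n)}(\tilde I)'.
$$
By (\ref{bdl}) we have $\Delta^{1/4}h=e^{-\d L_0}Pe$, while
$\Delta^{-1/4}k=Pe$. Hence
$$
\ip hk=\ip{e^{-\d L_0}Pe}{Pe}\ge e^{-\d n}|\ip e{Pe}|^2\ge\tfrac9{16}e^{-\d n}.
$$
It remains to divide by $\|h\|\,\|k\|\le e^{a/2}$.
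\end{proof}

\begin{Thm}\label{local}
The local net $\R_u$ has splitting distance $\d_0=\b_0/2$. In particular, for
every $\b_0\in(0,\infty)$ there is a local conformal net such that
$$
\Tr(e^{-\b L_0})<\infty\ \Leftrightarrow\ \b>\b_0,
$$
whose inclusions are split for $\d>\b_0/2$ and are not split for $\d<\b_0/2$.
\end{Thm}
\begin{proof}
By Proposition \ref{upper} we only have to consider $\d<\b_0/2$. Choose a pair
$h_j,k_j$ as in Lemma \ref{corr} in each irreducible summand of $u$, and put
$c_j=\ip{h_j}{k_j}$. By (\ref{bose}),
$$
\sum_jc_j^2\ge\tfrac14\sum_nm_ne^{-2\d n-2\pi\sqrt{2n}}=\infty .
$$
The commuting selfadjoint operators $x_j=\phi(h_j)\ot1$ and
$y_j=1\ot\phi(k_j)$ are affiliated with $\R_u(I)\vt\R_u(\tilde I)'$. In the
faithful normal state $\omega\ot\omega$ they are independent standard Gaussian
variables.

Suppose that the inclusion is split, and let $\varphi$ be the normal state of
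Lemma \ref{split}. In this state the pairs $(x_j,y_j)$ are independent and
centred Gaussian, with unit variances and covariance $c_j$. Put
$\gamma_m=\sum_{j\le m}c_j^2$ and $G_m=\sum_{j\le m}c_jx_jy_j$. Then $G_m$ has
mean $0$ and variance $\gamma_m$ in $\omega\ot\omega$, and it has mean
$\gamma_m$ and variance at most $2\gamma_m$ in $\varphi$. Its spectral
projection $e_m$ for $(\gamma_m/2,\infty)$ thus satisfies
$$
(\omega\ot\omega)(e_m)\le4/\gamma_m,\qquad \varphi(e_m)\ge1-8/\gamma_m .
$$
The first inequality gives $e_m\to0$ strongly, and the second then contradicts
the normality of $\varphi$.

For the last assertion take $m_n=\lfloor e^{\b_0n}\rfloor$.
\end{proof}

\subsection{Free products}

Let $\N_\k\subset\M_\k$, $\k=1,2$, be von Neumann algebras on $\H_\k$ with a
common cyclic and separating vector, denoted by $\Q$ in both cases. Write
$\H_\k^\circ=\H_\k\ominus\CC\Q$, and let $\N_\k^\circ$ and ${\M'_\k}^\circ$ be
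the kernels of $\omega$ in $\N_\k$ and $\M_\k'$. The contraction $T_\k$ of this
inclusion is reduced by $\H_\k^\circ$. Let $t_\k$ be the squared
Hilbert--Schmidt norm of its restriction to $\H_\k^\circ$. As in (\ref{sup}),
$t_\k$ is the supremum of $|b_\k(X)|^2/\|D_\k^{1/4}X\|^2$ on
$$
\D_\k=\N_\k^\circ\Q\odot{\M'_\k}^\circ\Q .
$$

The free product Hilbert space is the direct sum of $\CC\Q$ and of the spaces
of \emph{words} $\H_{\k_1}^\circ\ot\cdots\ot\H_{\k_n}^\circ$ with alternating
indices. The free products $\N\subset\M$ are generated by the left actions of
the $\N_\k$ and of the $\M_\k$. The commutant $\M'$ is generated by the right
actions of the $\M_\k'$, and $\Q$ is cyclic and separating for $\N$ and $\M$;
see \cite{VDN} and \cite[Section 2.3]{LTU}. We let $\N_\k$ act on the left and
$\M_\k'$ on the right without further notation.

The next lemma replaces (\ref{unb}).

\begin{Lemma}\label{diffuse}
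Suppose that $\M_\k$ has no minimal projections, and let $\zeta\in\H_\k$. If
the functional $x\Q\ot y\Q\mapsto\ip\zeta{xy\Q}$ on $\D_\k$ is bounded for the
norm of $\H_\k\ot\H_\k$, then $\zeta=0$. In particular $\ker b_\k$ is dense in
$\H_\k^\circ\ot\H_\k^\circ$.
\end{Lemma}
\begin{proof}
There is $\tilde\zeta\in\H_\k^\circ\ot\H_\k^\circ$ with
$\ip{y^*\zeta}{x\Q}=\ip{\tilde\zeta}{x\Q\ot y\Q}$. Choose unitaries
$v_n\in\M_\k'$ tending weakly to $0$, and put $y_n=v_n-\omega(v_n)$. Then
$y_n\Q\to0$ weakly, so $\ip{\tilde\zeta}{\xi\ot y_n\Q}\to0$ uniformly for
$\|\xi\|\le1$. Also $\ip{y_n^*\zeta}{\Q}\to0$. Hence $\|y_n^*\zeta\|\to0$,
whereas $\|y_n^*\zeta\|\to\|\zeta\|$. Taking $\zeta=\Q$, we see that $b_\k$ is
unbounded, so its kernel is dense.
\end{proof}

\begin{Thm}\label{free}
If $\M_1$ and $\M_2$ have no minimal projections and $t_1t_2>1$, then
$\N'\cap\M=\CC$.
\end{Thm}
\begin{proof}
For $x_i\in\N_{\k_i}^\circ$ and $y_i\in{\M'_{\k_i}}^\circ$ with alternating
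indices $\k_1,\dots,\k_n$, the vector $x_1\cdots x_ny_1\cdots y_n\Q$ equals
\begin{multline}\label{fw}
\prod_{i=1}^n\omega(x_iy_i)\,\Q+\sum_{j=1}^n\Bigl(\prod_{i>j}\omega(x_iy_i)\Bigr)\\
\times\ x_1\Q\ot\cdots\ot x_{j-1}\Q\ot(x_jy_j\Q)^\circ\ot
y_{j-1}\Q\ot\cdots\ot y_1\Q ,
\end{multline}
where $(\cdot)^\circ$ is the component in $\H_{\k_j}^\circ$.

Apply Lemma \ref{power} to $b_1\ot b_2$ on $\D_1\odot\D_2$. We get
$X\in(\D_1\odot\D_2)^{\odot p}$ with $b(X)=1$, $SX=X$ and $\|X\|<1$. Let
$Y_n\in\N\vee\M'$ be the image of $X^{\ot n}$ under the linear map
$$
\bigotimes_i(x_i\Q\ot y_i\Q)\mapsto x_1x_2\cdots x_{2np}\,y_1y_2\cdots y_{2np}.
$$
When $Y_n\Q$ is expanded by (\ref{fw}), the terms with $j$ in the $(i+1)$-th
copy of $X$ do not depend on $n$ and have norm $O(\|X\|^i)$. Hence
$Y_n\Q\to\Q+\psi$, where $\psi$ is in the closed span of the words beginning
and ending with the index $1$.

Take $\sum_ih_i\Q\ot k_i\Q\in\ker b_2$ and $g\in\N_2^\circ$. Let
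$a=a_1\cdots a_m$ be an alternating product of elements of $\N_1^\circ$ and
$\N_2^\circ$, with $m\ge1$ and $a_1,a_m\in\N_1^\circ$. Put
$Q_n=\sum_ih_i\,a\,g\,k_i\,Y_n$. Then
$$
Q_n\Q\to\sum_ih_i\Q\ot a\Q\ot\bigl(gk_i\Q+g\Q\ot\psi\ot k_i\Q\bigr),
$$
where a final tensor factor $\Q$ is to be omitted. The vector
$v=\sum_ih_i^*k_i^*\Q$ lies in $\H_2^\circ$, so $g^*a^*v$ is a word beginning
and ending with the index $2$. On such a word $Y_n^*$ only adds letters. Thus
$$
\|Q_n^*\Q\|=\|Y_n^*g^*a^*v\|=\|SX\|^n\|g^*a^*v\|\to0 .
$$
By Lemma \ref{perp} and the density of $\ker b_2$,
\begin{equation}\label{fv}
\xi\ot a\Q\ot\bigl(g\eta+g\Q\ot\psi\ot\eta\bigr)\in\V,\qquad
\xi,\eta\in\H_2^\circ .
\end{equation}

Let $x\in\N'\cap\M$. For fixed $\xi$ and $a$, define $\zeta\in\H_2$ by
$\ip\zeta w=\ip{x\Q}{\xi\ot a\Q\ot w}$, $w\in\H_2$. By (\ref{fv}),
$$
\ip\zeta{gy\Q}=-\ip{x\Q}{\xi\ot a\Q\ot g\Q\ot\psi\ot y\Q},\qquad
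g\in\N_2^\circ,\ y\in{\M_2'}^\circ .
$$
The right hand side is a bounded functional of $g\Q\ot y\Q$, so $\zeta=0$ by
Lemma \ref{diffuse}. This says that $x\Q$ is orthogonal to all words of length
at least $2$ beginning with the index $2$. Exchanging the indices, we conclude
that $x\Q=c\Q+\zeta_1+\zeta_2$ with $\zeta_\k\in\H_\k^\circ$.

Finally let $0\ne g\in\N_1^\circ$, and choose $y_n\in{\M_1'}^\circ$ with
$y_n\Q\to g\Q$. The component of $gx\Q$ in $\H_1^\circ\ot\H_2^\circ$ is
$g\Q\ot\zeta_2$. But $gx\Q=xg\Q=\lim y_nx\Q$ has no such component. So
$\zeta_2=0$, and likewise $\zeta_1=0$. Hence $x=c$.
\end{proof}

The free product of local conformal nets is a twisted local conformal net
\cite[Section 4]{LTU}.

\begin{Cor}\label{freenets}
Let $\A$ be the free product of finitely many, and at least two, local
conformal nets. Then $\A(I)\subset\A(\tilde I)$ is split if $\d>\b_0/2$, and
has trivial relative commutant if $\d<\b_0/2$.
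\end{Cor}
\begin{proof}
The first assertion is Proposition \ref{upper}. Write $\A$ as the free product
of two conformal nets, and let $1+f_\k(\b)$ be their partition functions.
Summing over alternating words, we see that the partition function of $\A$ is
finite if and only if $f_1(\b)f_2(\b)<1$. Since $f_1f_2$ is strictly decreasing
where it is finite, $f_1(\b)f_2(\b)>1$ for $\b<\b_0$. By (\ref{bdl}),
$t_\k=f_\k(2\d)$, and Theorem \ref{free} applies.
\end{proof}

A two-dimensional \emph{Borchers triple} $(\M,U,\Q)$ consists of a von Neumann
algebra $\M$, a unitary representation $U$ of $\RR^2$ with spectrum in the
forward light cone, and a cyclic and separating vector $\Q$ for $\M$. One
requires that $\CC\Q$ be the space of $U$-invariant vectors, and that
$\M_a=U(a)\M U(a)^*$ be contained in $\M$ for $a$ in the right wedge. The
\emph{double cone algebras} are the relative commutants $\M_a'\cap\M$. Free
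products of Borchers triples are Borchers triples \cite[Section 5]{LTU}.

\begin{Cor}\label{borchers}
The free product of finitely many, and at least two, Borchers triples with
$\M_\k\ne\CC$ has trivial double cone algebras.
\end{Cor}
\begin{proof}
By associativity we may assume that there are two triples. It is enough to show
that, for any triple with $\M\ne\CC$, the algebra $\M$ has no minimal
projections and the contraction $T$ of $\M_a\subset\M$ is not compact. Indeed
we then have $t_1=t_2=\infty$ in Theorem \ref{free}.

By Borchers' theorem \cite{Bo}, $\Delta^{it}U(a)\Delta^{-it}=U(\Lambda_ta)$,
where $\Delta=\Delta_\M$ and $\Lambda_t$ is the boost group. The spectral
measure of $U$ in a $\Delta^{it}$-invariant vector is finite and boost
invariant, hence concentrated at $0$. So $\omega$ has trivial centralizer in
$\M$. This makes $\M$ a factor which is not of type I.

Moreover $\Delta^{it}\Delta_{\M_a}^{-it}=U(\Lambda_ta-a)$ commutes with $U$,
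and so does its analytic continuation $T$. If $T$ were compact, $T^*T$ would
have a non-zero finite-dimensional eigenspace in $\Q^\perp$. Then $U$ would
have an eigenvector $\xi$ with non-zero momentum. The vectors $\Delta^{it}\xi$,
$t\in\RR$, would be mutually orthogonal, contradicting strong continuity.
\end{proof}

\emph{Remark.} Theorem \ref{local} and Corollary \ref{freenets} make no claim
at the critical distance $\d=\b_0/2$.

\smallskip\noindent
All our lower bounds on $\d_0$ use the structure of the models. The general
case remains open.

\smallskip\noindent
{\it Problem.} Is $\d_0=\b_0/2$ for every conformal net? In particular, does
the split property imply the trace class condition without diffeomorphism
covariance?

\begin{thebibliography}{99}

\bibitem{Bo} H.-J. Borchers: ``The CPT-theorem in two-dimensional theories of
local observables'', Commun. Math. Phys. {\bf 143}, 315--332 (1992).

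\bibitem{BDL} D. Buchholz, C. D'Antoni, R. Longo: ``Nuclearity and thermal
states in conformal field theory'', Commun. Math. Phys. {\bf 270}, 267--293
(2007), arXiv:math-ph/0603083.

\bibitem{CdS} R. Correa da Silva: ``Twisted Araki--Woods algebras: structure
and inclusions'', Trends in Mathematics, 307--315 (2026),
doi:10.1007/978-3-032-21578-9\_26.

\bibitem{CL} R. Correa da Silva, G. Lechner: ``Modular structure and inclusions
of twisted Araki-Woods algebras'', Commun. Math. Phys. {\bf 402}, 2339--2386
(2023).

\bibitem{DDFL} C. D'Antoni, S. Doplicher, K. Fredenhagen, R. Longo:
``Convergence of local charges and continuity properties of $W^*$-inclusions'',
Commun. Math. Phys. {\bf 110}, 325--348 (1987).

\bibitem{DAL} C. D'Antoni, R. Longo: ``Interpolation by type I factors and the
flip automorphism'', J. Funct. Anal. {\bf 51}, 361--371 (1983).

\bibitem{DLR} C. D'Antoni, R. Longo, F. Radulescu: ``Conformal nets, maximal
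temperature and models from free probability'', J. Operator Theory {\bf 45},
195--208 (2001), arXiv:math/9810003.

\bibitem{Fe} W. Feller: ``An Introduction to Probability Theory and Its
Applications'', Vol. II, 2nd ed., Wiley, New York 1971.

\bibitem{GLW} D. Guido, R. Longo, H.-W. Wiesbrock: ``Extensions of conformal
nets and superselection structures'', Commun. Math. Phys. {\bf 192}, 217--244
(1998).

\bibitem{HT} A.G. Henriques, J.E. Tener: ``A genus zero functorial CFT
associated to the vacuum sector of a conformal net'', arXiv:2608.24437.

\bibitem{HK} A. Herderschee, J. Kudler-Flam: ``Stringy algebras, stretched
horizons, and quantum-connected wormholes'', arXiv:2510.01556.

\bibitem{HR} C. Houdayer, \'E. Ricard: ``Approximation properties and absence
of Cartan subalgebra for free Araki--Woods factors'', Adv. Math. {\bf 228},
764--802 (2011).

\bibitem{LTU} R. Longo, Y. Tanimoto, Y. Ueda: ``Free products in AQFT'', Ann.
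Inst. Fourier {\bf 69}, 1229--1258 (2019), arXiv:1706.06070.

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner: ``Conformal covariance and
the split property'', Commun. Math. Phys. {\bf 357}, 379--406 (2018).

\bibitem{S} D. Shlyakhtenko: ``Free quasi-free states'', Pacific J. Math.
{\bf 177}, 329--368 (1997).

\bibitem{Va} S. Vaes: ``\'Etats quasi-libres libres et facteurs de type III
(d'apr\`es D. Shlyakhtenko)'', Ast\'erisque {\bf 299}, 329--350 (2005).

\bibitem{VDN} D.V. Voiculescu, K. Dykema, A. Nica: ``Free Random Variables'',
CRM Monograph Series 1, AMS, Providence 1992.

\bibitem{Xu} F. Xu: ``Mutual information and the global index for conformal
nets'', arXiv:2612.01718.

\end{thebibliography}
\end{document}
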